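# The Carathéodory and Teichmüller metrics differ on the universal Teichmüller space and agree on the ornithorynque

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Carathéodory and Teichmüller metrics differ at every point of every Teichmüller space of dimension at least four. This settles the seven cases left open by Lin and Markovic, including the universal Teichmüller space. Consequently, the two metrics coincide only in dimension at most one. We also prove that the ornithorynque Teichmüller disc is a holomorphic retract of $T_{1,3}$, which disproves the Gekhtman–Markovic conjecture. Both results can be phrased in terms of contact with the pluricomplex Green function, studied by Krushkal.

## 1. Introduction

Let $X$ be a hyperbolic Riemann surface and $T(X)$ its Teichmüller space, with markings taken relative to the ideal boundary. Thus $T(\mathbb D)$ is the universal Teichmüller space. The Carathéodory distance is defined by
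$$\tanh d_C(x,y)=\sup\{|F(y)| : F:T(X)\to\mathbb D\text{ holomorphic},\ F(x)=0\}.$$
By the theorem of Royden and Gardiner, the Teichmüller distance $d_T$ is the Kobayashi distance, so $d_C\le d_T$.

A nonzero integrable holomorphic quadratic differential $q$ generates the Teichmüller disc $\varphi(\lambda)=[\lambda\bar q/|q|]$, $\lambda\in\mathbb D$. This disc is a *holomorphic retract* if $F\circ\varphi=\mathrm{id}$ for some holomorphic $F:T(X)\to\mathbb D$. By normal families and the Schwarz lemma, this happens exactly when $d_C=d_T$ for one, equivalently every, pair of distinct points of the disc.

### Previous results

**For which $X$ is $d_C=d_T$?** Markovic [Ma] proved that $d_C\ne d_T$ for closed surfaces of genus at least two. The same holds for every $T_{g,n}$ of dimension at least two [GM]. Lin and Markovic [LM] extended this to all Teichmüller spaces of dimension at least two, with seven possible exceptions, which they left open. These are the spaces of:

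- the disc with at most two punctures;
- the annulus with at most one puncture;
- the three-holed sphere with at most one puncture.

For $T(\mathbb D)$, the earlier literature contains conflicting assertions. Non-coincidence is asserted in [K85], and coincidence in later papers such as [K14, Theorem 1.2]. We use neither, and Theorem A refutes the second.

**Which Teichmüller discs are retracts?** Kra [Kra] proved that a disc in $T_{g,n}$ is a retract if all zeros of $q$ away from the punctures have even order. Gekhtman and Markovic [GM] conjectured the converse and proved it for $T_{0,5}\cong T_{1,2}$. Lin and Su [LS] proved it for $T_{0,6}\cong T_{2,0}$.

Apisa, Aygun, Novikov and Zimmer [AANZ] proved the converse for all $T_{0,n}$, and generically in all but five families of strata. They also proved it for all $T_{1,n}$, except possibly for discs coming from the *ornithorynque*. This is the family
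$$y^3=f(x),\qquad q=dx^2/f(x),$$
where $f$ is a cubic with distinct roots and the three points at infinity are the punctures. Here $q$ has three simple zeros, none at a punctured point.

### New results

**Theorem A.** *Suppose $4\le\dim T(X)\le\infty$. At every point $x\in T(X)$, some tangent vector has Carathéodory length strictly smaller than its Teichmüller length. There are also points $y$ arbitrarily close to $x$ with $d_C(x,y)<d_T(x,y)$.*

*In $T(\mathbb D)$, for all sufficiently small $\varepsilon\neq0$, we have $d_C<d_T$ for every pair of distinct points of the Teichmüller disc of $z^2(z+\varepsilon)\,dz^2$.*

**Corollary B.** *We have $d_C=d_T$ on $T(X)$ if and only if $\dim T(X)\le1$. No Teichmüller space of dimension at least two is biholomorphic to a convex domain in a complex Banach space.*

For $T(\mathbb D)$, the last statement answers a question of Sullivan, recorded in [K15], where the Hilbert space case is treated.

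**Theorem C.** *The ornithorynque disc is a holomorphic retract of $T_{1,3}$. It remains a retract when any finite set of additional points is marked. Hence the Gekhtman–Markovic conjecture is false in $T_{1,n}$ for every $n\ge3$.*

Combining Theorem C with Kra's theorem and the genus-one theorem of [AANZ] quoted above completes the classification in genus one. This is our only use of [AANZ].

**Corollary D.** *A Teichmüller disc in $T_{1,n}$ is a holomorphic retract if and only if either all zeros of its differential away from the punctures have even order, or it is the ornithorynque with $n-3$ additional points marked.*

We do not classify the retracts in higher genus.

### Method

Krushkal [K92] proposed studying invariant metrics and extremal maps through the pluricomplex Green function $g$ of $T(X)$. By comparing $T(X)$ with the ball of Beltrami coefficients, he obtained $g=\log\tanh d_T$; see [Mi] for another proof in finite dimensions. In this picture, a coefficient $\mu$ is extremal when a plurisubharmonic competitor for $g$, pulled back to the ball, touches $\log\|\mu\|_\infty$ [K92, Theorem 3]. A disc is a retract when the touching competitor can be taken of the form $\log|F|$.

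For Theorem A we let the base point move. The Schwarz lemma at each point gives an $L^1$ bound on $dF$. A mean value argument shows that contact at one point spreads along a holomorphic curve of base points. This curve has a cusp, at which the Hessian of $F$ would fail to be symmetric.

For Theorem C we construct a retraction from a period map to the unit ball of $\mathbb C^3$. The Schwarz lemma bound above corresponds to the elementary inequality $g\le\log\tanh d_T$ in Krushkal's formula.

Several ideas are borrowed. Seeking a contradiction where singularities collide goes back to Markovic [Ma]. Exploiting the non-smoothness of the $L^1$ norm at multiple zeros goes back to Royden. The curve in §3 is the familiar flat-surface operation of breaking up a zero, and the normal form in §4 is due to Hubbard and Masur [HM]. The period map in §5 was suggested by the complex hyperbolic structures on the $D_4$ arrangement complement in [CHL].

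## 2. Calibrated differentials

Let $L^\infty(X)$ be the space of bounded Beltrami differentials, $M(X)$ its open unit ball, and $\Phi:M(X)\to T(X)$ the projection. Let $Q(X)$ be the space of holomorphic quadratic differentials with $\|q\|=\int|q|<\infty$. In coordinates, integrals are taken against Lebesgue measure. We use two standard facts [GL].

**(T1)** The map $\Phi$ is a holomorphic submersion, and $\ker d\Phi_0=Q(X)^\perp$. The Teichmüller length of $\nu$ is $\|\nu\|_T=\sup_{\|q\|=1}|\int\nu q|$, and
$$d_T(\Phi(0),\Phi(t\nu))=|t|\,\|\nu\|_T+o(t).$$

**(T2)** A quasiconformal map $f:X\to Y$ with coefficient $\mu$ identifies $T(Y)$ biholomorphically and isometrically with $T(X)$, sending the base point to $\Phi(\mu)$. A tangent vector $\nu$ to $M(X)$ at $\mu$ corresponds to
$$f_*\nu=\Big(\frac{\nu}{1-|\mu|^2}\,\frac{f_z}{\overline{f_z}}\Big)\circ f^{-1},\qquad\text{so that}\qquad \int_Y(f_*\nu)\,\phi=\int_X\nu\,(\phi\circ f)\,f_z^2 .$$

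For holomorphic $F:T(X)\to\mathbb D$, put $\hat F=F\circ\Phi$ and $\ell_F=d\hat F_0$. The Carathéodory length of $\nu$ is
$$\|\nu\|_C=\sup\{|\ell_F(\nu)|:\hat F(0)=0\}.$$
In infinite dimensions $\ell_F$ need not be given by a quadratic differential, so we isolate the part that is.

**Lemma 1.** *We have $\|\ell_F\|\le1$. There is a net $\phi_\alpha$ in the closed unit ball of $Q(X)$, converging locally uniformly to some $\sigma$, such that $\int\nu\phi_\alpha\to\ell_F(\nu)$ for all $\nu\in L^\infty(X)$. In particular, $\|\sigma\|\le1$ and*
$$\ell_F(\nu)=\int\nu\sigma\quad\text{for all compactly supported }\nu .$$

*Proof.* The function
$$\log\left|\frac{\hat F-\hat F(0)}{1-\overline{\hat F(0)}\hat F}\right|$$
is a competitor for the Green function $\log\|\mu\|_\infty$ of $M(X)$ with pole at $0$. It is therefore at most $\log\|\mu\|_\infty$; this is the Schwarz lemma. Hence $\|\ell_F\|\le1$.

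By (T1), $\ell_F$ lies in the closed unit ball of $(L^\infty(X)/Q(X)^\perp)^*=Q(X)^{**}$. Goldstine's theorem gives the net, and Montel's theorem gives a locally uniformly convergent subnet. ∎

The last formula of the lemma determines $\sigma$. We call $\sigma$ the *regular part of $dF$ at $X$*. A nonzero $q\in Q(X)$ is *calibrated* if $q/\|q\|$ is the regular part of $dF$ for some holomorphic $F:T(X)\to\mathbb D$. This property is unchanged when $q$ is multiplied by a nonzero constant.

**Lemma 2.**

(a) *If $\|\nu\|_C=\|\nu\|_T$ for all $\nu\in L^\infty(X)$, then every nonzero $q\in Q(X)$ is calibrated.*

(b) *Let $X=\mathbb D$, and let $q$ be a polynomial with no zeros on $\partial\mathbb D$. If its Teichmüller disc is a retract, then $q$ is calibrated.*

*Proof.* Normalize $\|q\|=1$ and put $\mu=\bar q/|q|$.

(a) Fix a closed coordinate disc $K$, and put $m=\int_K|q|>0$. For $0<\delta<1$ let
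$$\nu_\delta=(1-\delta)\mu+\delta\,\mathbf 1_K\mu .$$
Pairing with $q$ gives $\|\nu_\delta\|_T\ge1-\delta+\delta m$. So there is $F_\delta$, vanishing at the base point, with
$$\operatorname{Re}\ell_{F_\delta}(\nu_\delta)\ge1-\delta+\delta m-\delta^2 .$$
Since $\|\ell_{F_\delta}\|\le1$, it follows that
$$\operatorname{Re}\ell_{F_\delta}(\mathbf 1_K\mu)\ge m-\delta,\qquad \operatorname{Re}\ell_{F_\delta}(\mu)\ge1-3\delta .$$

Let $F$ be the pointwise limit of $F_\delta$ along an ultrafilter as $\delta\to0$. By the Cauchy estimates, $F$ is holomorphic and directional derivatives converge. Since $F$ vanishes at the base point, it maps into $\mathbb D$. Thus $\ell_F(\mu)=1$ and $\operatorname{Re}\ell_F(\mathbf 1_K\mu)\ge m$.

The functional $h\mapsto\ell_F(h\mu)$ on bounded measurable functions has norm one and takes the value one at $h=1$. It is therefore positive. So the regular part $\sigma$ satisfies $\sigma\mu\ge0$, and the meromorphic function $\sigma/q$ is a constant $c\ge0$. Now $cm=\ell_F(\mathbf 1_K\mu)\ge m$, while $c=\|\sigma\|\le1$. Hence $\sigma=q$.

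(b) A retraction $F$ satisfies $\ell_F(\mu)=1$. For $\nu=z^j\bar z^k$, the integral $\int_{\mathbb D}\nu\phi$ is a fixed multiple of a Taylor coefficient of $\phi$. Lemma 1 therefore gives $\ell_F(\nu)=\int\nu\sigma$ for these $\nu$. By Stone–Weierstrass, the same holds for all $\nu\in C(\overline{\mathbb D})$.

Our $\mu$ is the sum of such a function and a compactly supported one. So $\int\mu\sigma=1\ge\|\sigma\|$. This forces $\sigma\mu\ge0$, and hence $\sigma=q$. ∎

## 3. A local obstruction

Put
$$p_a(w)=(w+2a)(w-a)^2=w^3-3a^2w+2a^3 .$$

**Proposition 3.** *There is an absolute constant $r>0$ with the following property. Let $Y$ be a hyperbolic Riemann surface and $q\in Q(Y)$. Suppose that some coordinate $w$ maps an open subset of $Y$ onto $\{|w|<3\}$, and that $q=p_{a_0}(w)\,dw^2$ there, with $0<|a_0|<r$. Then $q$ is not calibrated.*

### Step 1. Moving the double zero

Let
$$R_a(w)=(w+2a)^3(w-3a)^2=w^5-15a^2w^3-10a^3w^2+60a^4w+72a^5 .$$
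Then $R_a'=5(w+2a)^2(w-3a)(w-a)$, and $p_a=(R_a')^2/(25R_a)$. So the relation $z^5=R_a(w)$ implies
$$z^3dz^2=p_a(w)\,dw^2 .$$
The solution with $w\sim z$ at infinity has the form
$$w=\chi_a(z)=z+\sum_{n\ge1}c_na^{n+1}z^{-n},\qquad c_1=3,\quad c_2=2 .$$
The series converges when $|z/a|$ exceeds an absolute constant. Define
$$f_a(z)=\begin{cases}\chi_a(z),&|z|\ge1,\\ z+\sum_{n\ge1}c_na^{n+1}\bar z^{\,n},&|z|\le1.\end{cases}$$

Choose $r\le1/10$ so small that, for $|a|<r$, the series for $\chi_a$ converges on $|z|\ge1/2$, and $f_a-\mathrm{id}$ has supremum norm and Lipschitz constant at most $1/4$. Then $f_a$ is a bi-Lipschitz homeomorphism of $\mathbb C$, conformal on $|z|>1$. Put
$$\Omega_a=f_a(\mathbb D),\qquad U_a=f_a(\{|z|<2\}).$$
The domain $\Omega_a$ has smooth boundary and contains $\{|w|<3/4\}$. Also $U_a\subset\{|w|<3\}$.

The surface $Y'=Y\setminus\overline{\Omega_{a_0}}$ has a collar $1<|z|<2$, where $z=f_{a_0}^{-1}(w)$. On this collar $q=z^3dz^2$. Let $X_a$ be the surface obtained by gluing $U_a$ to $Y'$ along the collar by $w=\chi_a(z)$. The differentials $q$ on $Y'$ and $p_a\,dw^2$ on $U_a$ glue to a differential $q_a\in Q(X_a)$, and $(X_{a_0},q_{a_0})=(Y,q)$.

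Extended by the identity on $Y'$, the map $f_a$ is a quasiconformal map $X_0\to X_a$. Write $e_n=n\bar z^{\,n-1}\mathbf 1_{\mathbb D}$. The Beltrami coefficient of $f_a$ is holomorphic in $a$ and equals
$$\mu_a=\sum_{n\ge1}c_na^{n+1}e_n=3a^2e_1+2a^3e_2+O(a^4).\tag{1}$$
We use $f_a$ to identify $T(X_a)$ with $T(X_0)$.

Suppose, for a contradiction, that $F$ calibrates $q$. Put $N=\|q\|$ and $G=N\,F\circ\Phi:M(X_0)\to\mathbb C$. Let $\sigma_a\in Q(X_a)$ be $N$ times the regular part of $dF$ at $X_a$. By Lemma 1 and (T2),
$$\|\sigma_a\|\le N,\qquad \sigma_{a_0}=q_{a_0},\tag{2}$$
and, for compactly supported $\nu$,
$$dG_{\mu_a}(\nu)=\int_{X_0}\nu\,(\sigma_a\circ f_a)\,(\partial_z f_a)^2 .\tag{3}$$

Call a family $\phi_a\in Q(X_a)$, $|a|<r$, *holomorphic* if it is jointly holomorphic in $a$ and the point, both on $Y'$ and in the coordinate $w$ on $U_a$, and $\int_{Y'}|\phi_a|$ is bounded. The family $q_a$ is holomorphic.

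The family $\sigma_a$ is holomorphic too. In (3), take $\nu$ to be the indicator of a small coordinate disc in $Y'$. By the mean value property, $\sigma_a(x)$ is holomorphic in $a$ for each $x\in Y'$. It is locally bounded by (2), hence jointly holomorphic. Cauchy's formula on the curve $\chi_a(\{|z|=3/2\})$ then gives joint holomorphy on the rest of $U_a$.

### Step 2. An integral formula

**Lemma 4.** *For every holomorphic family $\phi_a$ there is a holomorphic function $h$ such that, for $0<|a|<r$,*
$$\int_{X_a}\phi_a\frac{\bar q_a}{|q_a|}=h(a)+\frac{12\pi}{5}\,\frac{|a|^5}{a^3}\,\phi_a(a).\tag{4}$$
*Here $\phi_a(a)$ is the coefficient of $dw^2$ at $w=a$.*

*Proof.* On $Y'$ the differential $q_a=q$ does not depend on $a$. The integral over $Y'$ is a bounded pointwise limit of integrals over compact subsets, so it is holomorphic in $a$.

On $\Omega_a$ put
$$V=\frac{2|R_a|}{R_a'}=\frac{2\,|w+2a|^3\,\overline{(w-3a)}}{5\,(w+2a)^2\,(w-a)} .$$
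This function is locally Lipschitz away from $w=a$, and
$$\partial_{\bar w}V=\frac{|R_a|\,\overline{R_a'}}{\overline{R_a}\,R_a'}=\frac{\bar p_a}{|p_a|},\qquad \lim_{w\to a}(w-a)V=-\frac{12}{5}\,\frac{|a|^5}{a^3}.$$
On $\partial\Omega_a$ we have $|R_a|=|z|^5=1$. Applying Stokes' theorem outside a shrinking disc about $w=a$ gives
$$\int_{\Omega_a}\phi_a\frac{\bar p_a}{|p_a|}=\frac1{i}\oint_{\partial\Omega_a}\frac{\phi_a}{R_a'}\,dw+\frac{12\pi}{5}\,\frac{|a|^5}{a^3}\,\phi_a(a).$$
The contour can be moved to $|w|=1/2$, so the contour integral is holomorphic in $a$. ∎

Apply (4) to $\phi_a=q_a$. Since $p_a(a)=0$, the real function $\|q_a\|$ is holomorphic, hence constant. Thus $\|q_a\|=N$.

### Step 3. Contact propagates

**Lemma 5.** *We have $\sigma_a=q_a$ for all $|a|<r$.*

*Proof.* Put $\phi_a=\sigma_a-q_a$, so that $\phi_{a_0}=0$. Near $a_0$, fix a branch of $a^{1/2}$ and use the coordinate $\beta=a^{5/2}-a_0^{5/2}$. Since $|a|^5=a^{5/2}\big(\overline{a_0^{5/2}}+\bar\beta\big)$, formula (4) becomes
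$$L(\beta):=\int_{X_a}\phi_a\frac{\bar q_a}{|q_a|}=h_1(\beta)+s(\beta)\,\bar\beta,\qquad s(\beta)=\frac{12\pi}{5}a^{-1/2}\phi_a(a).$$
The functions $h_1$ and $s$ are holomorphic and vanish at $0$. Write $\dot\phi(w)=\partial_\beta\phi_a(w)|_{\beta=0}$. Because $\phi_{a_0}$ vanishes identically,
$$s'(0)=\tfrac{12\pi}{5}\,a_0^{-1/2}\,\dot\phi(a_0).\tag{5}$$

Consider
$$D(\beta)=\int_{X_a}\Big(|\sigma_a|-\operatorname{Re}\frac{\sigma_a\bar q_a}{|q_a|}\Big)=\|\sigma_a\|-N-\operatorname{Re}L(\beta).$$
The integrand is nonnegative, and $D\le-\operatorname{Re}L$ by (2). Averaging over a small circle gives
$$0\le\frac1{2\pi}\int_0^{2\pi}D(\rho e^{i\theta})\,d\theta\le-\rho^2\operatorname{Re}s'(0).\tag{6}$$

Fix $w$ with $|w|<3/4$ and $p_{a_0}(w)\ne0$. At $w$, the integrand of $D$ is $|p_a|\,(|1+u|-1-\operatorname{Re}u)$, where $u=\phi_a/p_a$. For $\beta=\rho e^{i\theta}$ this equals
$$\frac{\rho^2}{2}\,|p_{a_0}|\,\Big(\operatorname{Im}\frac{e^{i\theta}\dot\phi}{p_{a_0}}\Big)^2+O(\rho^3).$$
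Divide (6) by $\rho^2$, discard the region outside $|w|<3/4$, and apply Fatou's lemma in $(\theta,w)$. We obtain
$$\frac14\int_{|w|<3/4}\frac{|\dot\phi|^2}{|p_{a_0}|}\le-\operatorname{Re}s'(0)<\infty .$$
Since $p_{a_0}$ has a double zero at $a_0$, finiteness forces $\dot\phi(a_0)=0$. By (5), $s'(0)=0$. Then (6) shows that $D(\beta)=0$ for a dense set of small $\beta$.

For each such $\beta$ we have $\sigma_a/q_a\ge0$. Fix $x\in Y'$ with $q(x)\neq0$. The function $a\mapsto\sigma_a(x)/q(x)$ is holomorphic on $|a|<r$, real near $a_0$, and equal to $1$ at $a_0$. So it is identically $1$. Thus $\sigma_a=q_a$ on $Y'$, and hence on $X_a$. ∎

### Step 4. The Hessian at $a=0$

On $\mathbb D$ we have $\partial_zf_a=1$ and $f_a=z+3a^2\bar z+2a^3\bar z^2+O(a^4)$. Therefore
$$p_a(f_a(z))=z^3+a^2(9z^2\bar z-3z)+a^3(6|z|^4+2)+O(a^4).$$
Use (3), Lemma 5, and $\int_{\mathbb D}z^j\bar z^k=\pi\delta_{jk}/(k+1)$. Since $e_1=1$ and $e_2=2\bar z$ on $\mathbb D$, we get
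$$dG_{\mu_a}(e_1)=4\pi a^3+O(a^4),\qquad dG_{\mu_a}(e_2)=3\pi a^2+O(a^4).$$

Let $S=d^2G_0$, a symmetric bilinear form. By (1),
$$dG_{\mu_a}(\nu)=dG_0(\nu)+3a^2S(e_1,\nu)+2a^3S(e_2,\nu)+O(a^4).$$
Comparing coefficients gives
$$S(e_2,e_1)=2\pi,\qquad S(e_1,e_2)=\pi .$$
This contradicts the symmetry of $S$ and proves Proposition 3. ∎

## 4. Proofs of Theorem A and Corollary B

**Lemma 6.** *Suppose $q,\phi\in Q(X)$ vanish at a point of $X$ to orders exactly three and exactly two, respectively. Then $q+\varepsilon\phi$ is not calibrated for any sufficiently small $\varepsilon\ne0$.*

*Proof.* Choose a relatively compact coordinate disc $|z|<\rho$ about the point, in which $q=z^3dz^2$. Let $\mathcal B$ be the Banach space of holomorphic functions on this disc with bounded derivative. Consider the holomorphic map
$$\mathcal B\times\mathbb C^2\to H^\infty,\qquad(\psi,s,t)\mapsto(\psi^3+s\psi+t)\,(\psi')^2 .$$
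Its derivative at $(z,0,0)$ is
$$(\gamma,s,t)\mapsto z^2(3\gamma+2z\gamma')+sz+t .$$
For $h\in H^\infty$, the equation $3\gamma+2z\gamma'=h$ has the unique holomorphic solution
$$\gamma(z)=\frac12\int_0^1h(\xi z)\sqrt\xi\,d\xi .$$
This solution is bounded, so by the equation its derivative is bounded too. Hence the derivative of our map is an isomorphism.

By the inverse function theorem, $q+\varepsilon\phi=(w^3+sw+t)\,dw^2$ with $w=\psi_\varepsilon(z)$, where $(\psi_\varepsilon,s,t)\to(z,0,0)$ as $\varepsilon\to0$. For small $\varepsilon$, the function $\psi_\varepsilon$ is univalent and its image contains $\{|w|<\rho/2\}$.

When $\varepsilon\ne0$, the cubic has a root $a$ of multiplicity exactly two. So it equals $p_a$, with $a\neq0$ and $a\to0$. Rescale $w$ by the fixed factor $6/\rho$. Proposition 3 then applies to a constant multiple of $q+\varepsilon\phi$. ∎

*Proof of Theorem A.* By (T2), it suffices to work at the base point. Choose four linearly independent elements of $Q(X)$, and a point where their Wronskian is nonzero. Their linear combinations realize every 3-jet at that point, so there are $q,\phi$ as in Lemma 6.

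By Lemma 2(a), there is $\nu$ with $\|\nu\|_C<\|\nu\|_T$. The Cauchy estimates give
$$|\hat F(t\nu)|\le|t|\,\|\nu\|_C+O(|t|^2),$$
uniformly over all $F$ with $\hat F(0)=0$. By (T1), $d_C(\Phi(0),\Phi(t\nu))<d_T(\Phi(0),\Phi(t\nu))$ for small $t\ne0$.

For $X=\mathbb D$, take $q=z^3dz^2$ and $\phi=z^2dz^2$. By Lemmas 6 and 2(b), the disc of $z^2(z+\varepsilon)\,dz^2$ is not a retract. ∎

*Proof of Corollary B.* In dimension at most one, $T(X)$ is a point or a disc. Dimensions two and three are covered by [Ma, GM], and all others by Theorem A. The last assertion follows because the Carathéodory and Kobayashi pseudodistances coincide on every convex domain in a complex Banach space [DTV]. ∎

## 5. The ornithorynque is a retract

Write $T=T_{1,3}$. For a cubic polynomial $P(x,y)$, put
$$\mathcal A(P)=\int_{\mathbb C^2}|P|^{-5/3}.$$
If $c\ne0$ and $\alpha$ is an invertible complex affine map, then
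$$\mathcal A(c\,P\circ\alpha)=|c|^{-5/3}\,|\det\alpha|^{-2}\,\mathcal A(P).\tag{7}$$
We compute this integral in two affine coordinate systems. The constants
$$\kappa_n=\int_{\mathbb C}|v^n-1|^{-5/3}\qquad(n=2,3)$$
are finite and positive.

### Step 1. The integral on the ornithorynque

For $\tau$ in the upper half-plane, let $f_\tau(x)=4x^3-g_2x-g_3$ be the Weierstrass cubic of $\mathbb Z+\tau\mathbb Z$. The affine curve
$$O_\tau=\{y^3=f_\tau(x)\}$$
is a torus with three punctures. The differential $q_\tau=dx^2/f_\tau$ has simple poles at the punctures and simple zeros at the three points where $y=0$.

The real-linear map $1\mapsto1$, $i\mapsto\tau$ descends through $\wp$ to the $x$-sphere. It lifts, continuously in $\tau$, to a quasiconformal map $O_i\to O_\tau$ with coefficient $\lambda\bar q_i/|q_i|$, where
$$\lambda=\frac{i-\tau}{i+\tau}.$$
Thus $\varphi(\lambda)=[O_\tau]$ is the Teichmüller disc of $q_i$, the ornithorynque disc.

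The substitution $y=f_\tau(x)^{1/3}v$ gives $\int_{\mathbb C}|y^3-f_\tau(x)|^{-5/3}=\kappa_3|f_\tau(x)|^{-1}$. Also, $\int_{\mathbb C}|f_\tau|^{-1}$ is half the area of $\mathbb C/(\mathbb Z+\tau\mathbb Z)$. Therefore
$$\mathcal A(y^3-f_\tau)=\frac{\kappa_3}{2}\operatorname{Im}\tau=\frac{\kappa_3}{2}\,\frac{1-|\lambda|^2}{|1+\lambda|^2}.\tag{8}$$

### Step 2. The integral on all of $T$

Represent a point $t\in T$ by a torus $E=\mathbb C/(\mathbb Z+\omega\mathbb Z)$ with marked points $u_1,u_2,u_3$. Since $T$ is simply connected, we may take $\omega$ and the $u_j$ to be holomorphic functions on $T$. With $\zeta$ the Weierstrass zeta function, put
$$x=\zeta(u-u_1)-\zeta(u-u_2)+\text{const},\qquad y=\zeta(u-u_3)-\zeta(u-u_2),$$
where the constant is chosen so that $x(u_3)=0$.

The functions $1,x,y$ form a basis of the functions with at most simple poles at the marked points. So $(x,y)$ embeds the punctured torus as an affine cubic, with points at infinity in the directions $[1:0]$, $[1:1]$, $[0:1]$.

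Let $P_t$ be its unique equation with cubic part $xy(y-x)$. It depends holomorphically on $t$. At $u_3$ we have $x=0$ and $y=\infty$, so $P_t$ has no $y^2$ monomial. Thus
$$P_t=xy^2+B(x)y+C(x),\qquad B=-x^2+\cdots,\quad\deg C\le2 .$$

The discriminant $\Delta=B^2-4xC$ is a monic quartic. The genus-one curve $E$ is birational to $v^2=\Delta(x)$, so the roots $w_1,\dots,w_4$ of $\Delta$ are distinct. They can be labelled as holomorphic functions on $T$, and
$$w_1w_2w_3w_4=B(0)^2.\tag{9}$$
A root vanishes exactly when $0$ is a branch value of $x$, that is, when $2u_3=u_1+u_2$ in $E$. This condition defines a proper analytic subset $Z\subset T$.

The substitution $y=(-B+v\sqrt\Delta)/(2x)$ turns $P_t$ into $\frac{\Delta}{4x}(v^2-1)$. Integrating first in $y$ gives
$$\mathcal A(P_t)=4^{2/3}\kappa_2\int_{\mathbb C}|x|^{-1/3}\prod_{j=1}^4|x-w_j|^{-2/3}.\tag{10}$$
This is finite and continuous on all of $T$. Indeed, locally uniformly in $t$, the integrand is $O(|x|^{-3})$ at infinity and, by Hölder's inequality, is bounded in $L^{3/2}_{\rm loc}$.

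### Step 3. A holomorphic map to the ball

We use the following classical result of Deligne and Mostow [DM, §§2–3]; see also [Th].

> Let $m_0,\dots,m_4\in(0,1)$ satisfy $1<\sum m_j<2$. For distinct $w_0,\dots,w_4\in\mathbb C$, put $\eta=\prod(x-w_j)^{-m_j}dx$. Join the five points, in any order, by a simple arc, and choose a branch of $\eta$ along one side of it. Let $J=(J_1,\dots,J_4)$ be the integrals of $\eta$ over the four subarcs. The $J_k$ are locally holomorphic functions of the $w_j$, and their linear span is independent of the choices. Moreover, $\int_{\mathbb C}\prod|x-w_j|^{-2m_j}=H(J,J)$ for a constant Hermitian form $H$ with one positive and three negative eigenvalues.

This applies to (10) on $T\setminus Z$, with $w_0=0$, $m_0=1/6$ and $m_1=\dots=m_4=1/3$. The next lemma shows that the periods extend across $Z$ without branching.

**Lemma 7.** *There are a holomorphic map $J:T\to\mathbb C^4$ and a Hermitian form $H$ of signature $(1,3)$ such that $\mathcal A(P_t)=H(J(t),J(t))$ for all $t\in T$.*

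*Proof.* At a point of $Z$ exactly one root vanishes, say $w_1$. By (9), on a small ball $W$ about this point we have $w_1=s^2$ with $s$ holomorphic. Shrinking $W$, choose $\delta>0$ with $|w_1|<\delta$ and $|w_j|>2\delta$ for $j\ge2$. The function $k(x)=\prod_{j\ge2}(x-w_j)^{-1/3}$ has a branch holomorphic on $W\times\{|x|<2\delta\}$.

At a point of $W\setminus Z$, choose an arc through $0,w_1,w_2,w_3,w_4$ in this order. Let it begin with the segment $[0,w_1]$ and cross the circle $|x|=\delta$ only at $x=\delta$. Since $1-m_0-m_1=1/2$, the substitution $x=s^2\xi$ gives
$$J_1=\text{const}\cdot s\int_0^1\xi^{-1/6}(1-\xi)^{-1/3}k(s^2\xi)\,d\xi .$$
This extends holomorphically to $W$.

The integrals $J_3$, $J_4$ and $\int_\delta^{w_2}\eta$ also extend, because their paths stay away from $0$ and $w_1$. So does the integral of $\eta$ once around $|x|=\delta$, starting at $\delta$. Collapsing that circle onto the two sides of the arc gives
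$$\oint_{|x|=\delta}\eta=(e^{-\pi i/3}-1)J_1-2\int_{w_1}^{\delta}\eta .$$
Hence $\int_{w_1}^\delta\eta$ extends holomorphically to $W$, and therefore so does $J_2$.

The span of the periods is a locally constant sheaf of holomorphic functions on $T\setminus Z$. Since $W\setminus Z$ is connected, we have shown that it extends to a locally constant sheaf of holomorphic functions on $T$. As $T$ is simply connected, a germ of $J$ extends to a holomorphic map on $T$.

Absorb the constant in (10) into $H$. The identity $\mathcal A(P_t)=H(J,J)$ then holds near the initial point. Both sides are real-analytic on the connected set $T\setminus Z$ and continuous on $T$, so it holds everywhere. ∎

In particular, $[J]$ maps $T$ holomorphically into the ball of $H$-positive lines in $\mathbb P^3$.

### Step 4. The retraction

The polynomials $P_{\varphi(\lambda)}$ and $y^3-f_\tau$ describe the same holomorphic family of punctured tori. They use two bases $1,x,y$ of the functions with at most simple poles at the punctures. Hence
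$$P_{\varphi(\lambda)}=c(\lambda)\,(y^3-f_\tau)\circ\alpha_\lambda,$$
where $c(\lambda)\neq0$ and the invertible affine map $\alpha_\lambda$ depend holomorphically on $\lambda$.

By (7), (8) and Lemma 7, there is a nowhere vanishing holomorphic function $h$ on $\mathbb D$ such that $v(\lambda)=J(\varphi(\lambda))/h(\lambda)$ satisfies
$$H(v(\lambda),v(\lambda))=1-|\lambda|^2 .$$
Take $H$ to be linear in its first argument, and write $v=\sum v_n\lambda^n$. Comparing coefficients of $\lambda^m\bar\lambda^n$ gives
$$H(v_0,v_0)=1,\qquad H(v_1,v_1)=-1,\qquad H(v_m,v_n)=0\ \text{ otherwise}.$$

Since $H$ has signature $(1,3)$, it is negative definite on the orthogonal complement of $v_0$ and $v_1$. So for every $t\in T$,
$$0<H(J(t),J(t))\le|H(J(t),v_0)|^2-|H(J(t),v_1)|^2 .$$
It follows that
$$F(t)=-\frac{H(J(t),v_1)}{H(J(t),v_0)}$$
is a holomorphic map $T\to\mathbb D$. Finally, $H(v(\lambda),v_0)=1$ and $H(v(\lambda),v_1)=-\lambda$, so
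$$F(\varphi(\lambda))=\lambda .$$
Thus $\log|F|$ touches the Green function $g(\,\cdot\,,\varphi(0))$ along the whole ornithorynque disc, and this disc is a retract.

If further points are marked, compose $F$ with the holomorphic forgetful map $T_{1,n}\to T_{1,3}$. That map carries the Teichmüller disc of $q_i$ to $\varphi$ and preserves the parameter $\lambda$. Choosing the new points away from the zeros of $q_i$ gives a counterexample to the conjecture for each $n\ge3$. This proves Theorem C. ∎

## References

[AANZ] P. Apisa, J. Aygun, D. Novikov, A. Zimmer, *The converse of Kra's theorem*, arXiv:2611.35276.

[CHL] W. Couwenberg, G. Heckman, E. Looijenga, *Geometric structures on the complement of a projective arrangement*, Publ. Math. IHÉS 101 (2005).

[DM] P. Deligne, G. D. Mostow, *Monodromy of hypergeometric functions and non-lattice integral monodromy*, Publ. Math. IHÉS 63 (1986).

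[DTV] S. Dineen, R. Timoney, J.-P. Vigué, *Pseudodistances invariantes sur les domaines d'un espace localement convexe*, Ann. Scuola Norm. Sup. Pisa (4) 12 (1985).

[GL] F. Gardiner, N. Lakic, *Quasiconformal Teichmüller Theory*, Amer. Math. Soc., 2000.

[GM] D. Gekhtman, V. Markovic, *Classifying complex geodesics for the Carathéodory metric on low-dimensional Teichmüller spaces*, J. Anal. Math. 140 (2020); arXiv:1711.04722.

[HM] J. Hubbard, H. Masur, *Quadratic differentials and foliations*, Acta Math. 142 (1979).

[Kra] I. Kra, *The Carathéodory metric on abelian Teichmüller disks*, J. Analyse Math. 40 (1981).

[K85] S. L. Krushkal, *Invariant metrics on Teichmüller spaces and quasiconformal extendability of analytic functions*, Ann. Acad. Sci. Fenn. Ser. A I Math. 10 (1985), 299–303.

[K92] S. L. Krushkal, *The Green function of Teichmüller spaces with applications*, Bull. Amer. Math. Soc. 27 (1992), 143–147.

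[K14] S. L. Krushkal, *Milin's coefficients, complex geometry of Teichmüller spaces and variational calculus for univalent functions*, arXiv:1405.4830.

[K15] S. L. Krushkal, *On shape of Hilbertian embedding of universal Teichmüller space*, Zb. Pr. Inst. Mat. NAN Ukr. 12 (2015), no. 3, 160–163.

[LM] Y. Lin, V. Markovic, *Carathéodory's metric on Teichmüller spaces*, arXiv:2603.21037.

[LS] K. Lin, W. Su, *The Carathéodory metric on Teichmüller space of genus two surface*, arXiv:2602.09751.

[Ma] V. Markovic, *Carathéodory's metrics on Teichmüller spaces and L-shaped pillowcases*, Duke Math. J. 167 (2018), 497–535.

[Mi] H. Miyachi, *Pluripotential theory on Teichmüller space I: Pluricomplex Green function*, arXiv:1810.04339.

[Th] W. Thurston, *Shapes of polyhedra and triangulations of the sphere*, Geom. Topol. Monogr. 1 (1998).
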